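# Near-optimal pseudorandom generators for polynomial phases, composite moduli and polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d$, we construct an explicit pseudorandom generator with seed length
$$O_d\big(\log n+\log(1/\varepsilon)\log\log(1/\varepsilon)\big)$$
that $\varepsilon$-fools both $e^{\mathrm iP(x)}$ and $\mathbf 1[P(x)\ge0]$ for every real polynomial $P$ of degree $d$ on $\{0,1\}^n$. This is optimal up to the factor $\log\log(1/\varepsilon)$. It gives near-optimal generators for constant-degree polynomials modulo any integer on Boolean inputs, and for constant-degree polynomial threshold functions under any product distribution. To my knowledge, no seed length polylogarithmic in $n/\varepsilon$ was known for quadratic polynomials modulo 6, for Boolean threshold functions of degree 2, or for Gaussian threshold functions of degree 3. The result also improves the best known generator for Boolean halfspaces.

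## 1. Introduction

Logarithms are in base 2, and $0<\varepsilon\le1/4$. Alphabets have the form $\Sigma=\mathbb F_2^a$ with $a\ge1$, and $m=|\Sigma|$. We write $\mathbb EF$ for the mean of $F$ under the uniform distribution. A map $G:\{0,1\}^s\to\Sigma^n$ *$\varepsilon$-fools* $F$ if $|\mathbb E(F\circ G)-\mathbb EF|\le\varepsilon$. It is *explicit* if it is computable in time $\mathrm{poly}(n,s)$.

A function $P:\Sigma^n\to\mathbb R$ has *degree at most $d$* if it is a sum of functions that each depend on at most $d$ coordinates. For such $P$, call $e^{\mathrm iP}$ a **$d$-phase** and $\mathbf 1[P\ge0]$ a **$d$-threshold**. For $m=2$, the $d$-thresholds are the usual polynomial threshold functions (PTFs) of degree $d$.

### 1.1 Results

**Theorem 1.** For all $d,n,m,\varepsilon$ there is an explicit generator that $\varepsilon$-fools all $d$-phases and all $d$-thresholds on $\Sigma^n$, with seed length
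$$(2d)^{O(d)}\Big(\log(nm)+\log\frac1\varepsilon\,\log\log\frac1\varepsilon\Big).$$
There is also one with seed length $2^{O(d)}\log(2n)\log(nm/\varepsilon)$.

**Corollary 2.** Fix $d$ and let $n\ge2$. There are explicit generators with error $\varepsilon$ for the following tests.

1. **Every modulus.** Seed length $O_d(\log n+\log(M/\varepsilon)\log\log(M/\varepsilon))$ preserves the distribution of $P(x)\bmod M'$ in total variation. This holds for every integer polynomial $P$ of degree at most $d$ on $\{0,1\}^n$ and every modulus $M'\le M$.
2. **Threshold functions.** Seed length $O_d(\log n+\log(1/\varepsilon)\log\log(1/\varepsilon))$ fools degree-$d$ PTFs on the Boolean cube. The same holds under the Gaussian measure, and under any product distribution on $\mathbb R^n$ given access to its quantile functions.
3. **Products of juntas.** The generators of Theorem 1 fool every product $\prod_{|S|\le d}f_S(x_S)$ with $f_S:\Sigma^S\to\mathbb C$ and $|f_S|\le1$.
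4. **Several thresholds.** Seed length $O_d(\Lambda\log\Lambda)$, where $\Lambda=r\log n+\log(1/\varepsilon)$, fools every Boolean function of $r$ degree-$d$ PTFs on the cube.

For $2^{-n}\le\varepsilon<1/4$, seed length $\Omega(\log(n/\varepsilon))$ is necessary even for halfspaces. Indeed, any $n$ points lie in a hyperplane, and fewer than $2^r$ points miss some subcube of codimension $r$. So for fixed $d$, our Boolean PTF generator is optimal up to a constant factor whenever $\varepsilon\ge n^{-1/\log\log n}$. In that range, enumerating the seeds estimates the acceptance probability of a PTF to within $\varepsilon$ in deterministic polynomial time.

### 1.2 Previous work

**Polynomials modulo $M$ on Boolean inputs.**

- For $M=2$, Viola [V], following [BV, L], obtained seed length $O(d\log n+d2^d\log(1/\varepsilon))$.
- For prime $M$, Lovett, Mukhopadhyay and Shpilka [LMS] obtained $O(\log n)$ when $M,d,\varepsilon$ are constants.
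- Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola [CHL+] recently obtained $d^2\,\mathrm{polylog}(n/\varepsilon)$ for Boolean-valued polynomials over any field. For prime $M$ this gives $\mathrm{poly}(d,M,\log(n/\varepsilon))$.
- For arbitrary $M$ and $d=1$, generators were given in [LRTV, GKM].

For $d\ge2$ and a modulus such as 6, the best earlier bound I know is $2^{O(\sqrt{\log n})}$ for constant $d,M,\varepsilon$. It comes from the generator of Luby, Veličković and Wigderson [LVW].

**Threshold functions.** For fixed $d$, the best earlier seed lengths I know are below. Here $c>0$ is any constant.

| Distribution | Degree | Seed length | Source |
|---|---|---|---|
| Boolean | 1 | $O(\log n+\log^2(1/\varepsilon))$ | Meka–Zuckerman [MZ] |
| Boolean | 1 | $O(\log(n/\varepsilon)(\log\log(n/\varepsilon))^2)$ | Gopalan–Kane–Meka [GKM] |
| Boolean | 2 | $O(\log n)+(1/\varepsilon)^{o(1)}$ | Kane–Rao [KR] |
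| Boolean | $d$ | $O_{c,d}(\varepsilon^{-11-c}\log n)$ | Kane [K2], after [MZ] |
| Boolean | $d$ | $\exp O\big(\sqrt{d\log n\,\log\log(n/\varepsilon)}\big)$ | Kabanets–Lu [KL] |
| Gaussian | 1 | $O(\log n+\log(1/\varepsilon)\log\log(1/\varepsilon))$ | Kothari–Meka [KoM] |
| Gaussian | 2 | $\mathrm{polylog}(n/\varepsilon)$ | Kane [K4] |
| Gaussian | $d$ | $O_{c,d}(\varepsilon^{-c}\log n)$ | Kane [K3] |

Corollary 2 matches the bound of [KoM] and improves every other row.

We do not remove the last $\log\log(1/\varepsilon)$ factor, so [V] remains better for $M=2$. Our dependence on $d$ is at least exponential. For large $d$, [CHL+] is better over small prime fields, and the $(d/\varepsilon)^{O(1)}\log n$ generator of Kelley and Meka [KeM] is better in Gaussian space when $\varepsilon$ is not too small.

### 1.3 The idea

Our argument resembles Kane's proof that limited independence fools Gaussian PTFs [K1]. That proof has three steps.

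1. Smooth the test.
2. Expand it, so that limited independence matches the low-order terms exactly.
3. Dominate the remainder by a nonnegative quantity whose mean can be computed as if the input were truly random.

Kane uses $d$ different truncation orders, which grow as the degrees of the pieces fall.

Limited independence alone cannot give Theorem 1. It does not fool parity, and halfspaces need roughly $\varepsilon^{-2}$-wise independence. Our argument has similar steps and a similar hierarchy of orders, but a different dominating quantity. In [K1] it is a low-degree polynomial. Here it is the squared remainder, which we show is a *combination of phases of degree $d-1$*. Its mean can therefore be computed by induction on $d$. This plays a role like that of Kane's structure theorem. The smoothing comes from the randomness that we leave for later rounds of the construction.

Several ideas are borrowed. Lowering the degree by Cauchy–Schwarz is Weyl differencing, used for generators in [BV, L, V]. Grouping Fourier characters by their $k$-th nonzero coordinate is due to Forbes and Kelley [FK]. Hashing coordinates into buckets is used in [MZ]. Iterated reduction of the alphabet and dimension, and the passage from phases to thresholds, follow [GKM]. The final pairing stage is modeled on Nisan's generator [N].

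## 2. Preliminaries

**Characters.** For a finite set $W$ and $\gamma\in\Sigma^W$, let $\chi_\gamma(x)=(-1)^{\sum_i\langle\gamma_i,x_i\rangle}$. Write $\operatorname{supp}\gamma=\{i:\gamma_i\ne0\}$ and $|\gamma|=|\operatorname{supp}\gamma|$. The characters form an orthonormal basis, and we write $F=\sum_\gamma\hat F(\gamma)\chi_\gamma$. Every character is a 1-phase. A product of $d$-phases is a $d$-phase.

**Limited independence.** A sequence is *$K$-wise independent* if any $K$ or fewer of its entries are independent and uniform. After conditioning on $r\le K$ fixed entries, the others are $(K-r)$-wise independent. A $K$-wise independent sequence of $n$ strings of $b$ bits can be sampled explicitly from $O(K(b+\log n))$ bits, by evaluating a random polynomial over a binary field.

Given alphabets $\Gamma,\Sigma$ of sizes $q,m$, fix a pairwise independent family $\mathcal H$ of maps $\Gamma\to\Sigma$ indexed by $2\log\max(q,m)$ bits. Affine maps over a binary field, followed by a projection, will do. For uniform $h\in\mathcal H$, for $v,v'\in\Gamma$, and for $a,a'\in\Sigma$ not both zero,
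$$\mathbb E\,\chi_a(h(v))\chi_{a'}(h(v'))=\mathbf 1[a=a'\text{ and }v=v'].\tag{1}$$

**Lemma 3.** Let $F(u,z)$ be a $j$-phase, $j\ge1$, with its coordinates split into two groups. For fixed $u,u'$, the function $z\mapsto F(u,z)\overline{F(u',z)}$ is a $(j-1)$-phase.

*Proof.* Write $F=e^{\mathrm iP}$. In $P(u,z)-P(u',z)$, the summands that involve only $z$ cancel. Every other summand involves at most $j-1$ coordinates of $z$. ∎

**Lemma 4.** There is an absolute constant $C_0\ge1$ such that every $d$-threshold on $\Sigma^n$ equals $\sum_rc_rF_r$, where the $F_r$ are $d$-phases and $\sum_r|c_r|\le C_0(nm)^{2d}$.

*Proof.* A function of degree at most $d$ is a linear combination of the $L\le(nm)^d$ characters with $|\gamma|\le d$. So a $d$-threshold is a halfspace in $L$ features with values $\pm1$.

Every halfspace on $\{\pm1\}^L$ can be represented with integer weights and threshold of magnitude $2^{O(L\log L)}$ [MTT]. Hence our function equals $\mathbf 1[P'\ge0]$, where $P'$ is integer-valued of degree at most $d$, and $|P'|<T$ for an integer $T\ge2$ with $\log T=O(L^2)$.

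Let $\psi$ be the indicator of $\{0,\dots,T-1\}$ in $\mathbb Z_{2T}$. Then
$$\mathbf 1[P'\ge0]=\psi(P')=\sum_{-T<r\le T}\hat\psi(r)e^{\pi\mathrm irP'/T}.$$
Summing a geometric series gives $|\hat\psi(r)|\le1/(2|r|)$ for $r\ne0$. Thus $\sum_r|\hat\psi(r)|=O(\log T)$. ∎

## 3. The basic step

Fix $n$ and alphabets $\Sigma,\Gamma$ of sizes $m,q$. Put
$$N=nm,\qquad t=q^{14},$$
and fix $\theta\in\{1,q^{-2}\}$. Call a value $v\in[t]$ *private* if $v\le\theta t$. The choice $\theta=1$ will reduce the alphabet. The choice $\theta=q^{-2}$ will also reduce the dimension.

### 3.1 Ordered partitions

For $W\subseteq[n]$, a map $g:W\to[t]$ defines an ordered partition $\pi(g)$ of $W$ into *blocks*.

- First come the singletons $\{i\}$ with $g(i)$ private, in increasing order of $i$.
- Then come the nonempty fibers $g^{-1}(v)$ with $v$ not private, in increasing order of $v$.

The *$g$-order* on $W$ sorts by block, and by index within a block. For $B\subseteq W$ with $|B|\ge k$, define
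$$\sigma_{g,k}(B)=\#\{\text{blocks meeting the first $k$ elements of $B$ in the $g$-order}\}-1.$$

**Lemma 5.** Let $k\ge2$ be even and let $g$ be $k$-wise independent. If $\theta=q^{-2}$, assume $q\ge2k$. Then for every fixed $B$ with $|B|\ge k$,
$$\mathbb E_g\,q^{-\sigma_{g,k}(B)}\le2q^{-k/2}.$$

*Proof.* Let $\mathcal E$ be the event that the first $k$ elements of $B$ meet at most $k/2$ blocks. Outside $\mathcal E$ we have $\sigma_{g,k}(B)\ge k/2$. So it suffices to show $\Pr[\mathcal E]\le q^{-k}$. If $\theta=1$, then $\mathcal E$ never occurs. Let $\theta=q^{-2}$.

*Case $|B|\ge q^6$.* Fix $q^6$ elements of $B$, and let $Z$ count those with a private value. Its mean is $\mu=q^4$. The event $\mathcal E$ forces $Z<k\le\mu/2$.

Expand $\mathbb E(Z-\mu)^k$ into products of centered indicators, and group the $k$-tuples of indices by their equality pattern. There are at most $k^k$ patterns. A pattern with a singleton class contributes zero. Any other pattern has $r\le k/2$ classes and contributes at most $\mu^r$ in absolute value. By Markov's inequality,
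$$\Pr[\mathcal E]\le\frac{k^k\mu^{k/2}}{(\mu/2)^k}=\Big(\frac{2k}{q^2}\Big)^k\le q^{-k}.$$

*Case $|B|<q^6$.* On $\mathcal E$ there is a forest with $k/2$ edges on $B$ such that $g$ takes the same value at the two ends of each edge. There are at most $|B|^k\le q^{6k}$ forests with $k/2$ edges. Each touches at most $k$ vertices, so it has this property with probability $t^{-k/2}=q^{-7k}$. A union bound finishes the proof. ∎

### 3.2 The main lemma

Fix even integers $k_1\ge k_2\ge\dots\ge k_d\ge2$. If $\theta=q^{-2}$, assume $q\ge2k_1$. Define
$$K_0=2k_1,\qquad K_j=K_{j-1}+2k_j,$$
and define $e_j\ge0$ by
$$e_0=0,\qquad e_j^2=2n\,q^{-k_j/2}+n^2N^{2k_j}e_{j-1}.\tag{2}$$

A **$j$-system** on $W\subseteq[n]$ consists of a fixed partition $\rho$ of $W$ and random sequences
$$g_1,\dots,g_j\in[t]^W,\qquad h=(h_i)_{i\in W}\in\mathcal H^W.$$
These $j+1$ sequences are mutually independent, and each is $K_j$-wise independent.

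The *cells* of the system are the parts of the common refinement of $\rho,\pi(g_1),\dots,\pi(g_j)$. Whether $i$ and $i'$ share a cell depends only on $\rho$ and on the values of $g_1,\dots,g_j$ at $i$ and $i'$.

Give each cell $C$ a fresh, independent, uniform symbol $y_C\in\Gamma$. The *output* of the system is $X\in\Sigma^W$, where
$$X_i=h_i(y_{C(i)})$$
and $C(i)$ is the cell containing $i$.

For $j\ge1$, let $\mathcal C_j$ be the class of $j$-phases. Let $\mathcal C_0$ consist of the functions $c\chi_\gamma$ with $|c|=1$ and $|\gamma|\le2k_1$.

**Lemma 6.** Let $0\le j\le d$. If $X$ is the output of any $j$-system on any $W\subseteq[n]$, and $F:\Sigma^W\to\mathbb C$ belongs to $\mathcal C_j$, then
$$|\mathbb EF(X)-\mathbb EF|\le e_j.$$

*Proof.* Given $g_1,\dots,g_j$ and $y$, the string $X$ is $K_j$-wise independent. This proves the case $j=0$.

Let $j\ge1$, assume the lemma for $j-1$, and put $k=k_j$. **Condition on $g_j=g$ until Step 5.** This does not change the distribution of
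$$\omega=(g_1,\dots,g_{j-1},h).$$

**Step 1: expansion.** Write
$$F=F_{<k}+\sum_{\ell\in W}R_\ell.$$
Here $F_{<k}$ collects the Fourier terms with $|\gamma|<k$. The function $R_\ell$ collects those for which $\ell$ is the $k$-th element of $\operatorname{supp}\gamma$ in the $g$-order. By limited independence, $\mathbb EF_{<k}(X)=\mathbb EF$.

Fix $\ell$, and split $W$ into three sets:

- $W^-$ is the union of the blocks of $\pi(g)$ before the block of $\ell$;
- $W^0$ is the part of the block of $\ell$ up to and including $\ell$;
- $W^+$ is the set of all elements after $\ell$ in the $g$-order.

Put $V=W^0\cup W^+$. Let $\mathcal A$ be the set of pairs $(\alpha,\beta)\in\Sigma^{W^-}\times\Sigma^{W^0}$ with $|\alpha|+|\beta|=k$ and $\beta_\ell\ne0$. Then $|\mathcal A|\le N^k$. With $u$ uniform in $\Sigma^{W^-\cup W^0}$, define
$$G_{\alpha\beta}(z)=\mathbb E_u\big[F(u,z)\chi_{(\alpha,\beta)}(u)\big],\qquad T_{\alpha\beta}(x_V)=\chi_\beta(x_{W^0})\,G_{\alpha\beta}(x_{W^+}).$$
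The Fourier coefficients of $G_{\alpha\beta}$ are the numbers $\hat F(\gamma)$ for which $\gamma$ extends $(\alpha,\beta)$. Therefore
$$R_\ell(x)=\sum_{(\alpha,\beta)\in\mathcal A}\chi_\alpha(x_{W^-})\,T_{\alpha\beta}(x_V).$$

**Step 2: smoothing and squaring.** No cell meets both $W^-$ and $V$. So, given $\omega$, the strings $X_{W^-}$ and $X_V$ are independent. Put
$$c_\alpha(\omega)=\mathbb E_y\,\chi_\alpha(X_{W^-})\in[-1,1].$$
This number depends only on the entries of $\omega$ at the coordinates in $\operatorname{supp}\alpha$. We have
$$\mathbb ER_\ell(X)=\mathbb E\sum_{(\alpha,\beta)\in\mathcal A}c_\alpha(\omega)\,T_{\alpha\beta}(X_V).$$
By Cauchy–Schwarz,
$$|\mathbb ER_\ell(X)|^2\le\sum_{(\alpha,\beta),(\alpha',\beta')\in\mathcal A}\mathbb E\Big[c_\alpha c_{\alpha'}\,\big(T_{\alpha\beta}\overline{T_{\alpha'\beta'}}\big)(X_V)\Big].\tag{3}$$

**Step 3: the square has lower degree.** Fix one term of (3). Writing $z=x_{W^+}$,
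$$\big(T_{\alpha\beta}\overline{T_{\alpha'\beta'}}\big)(x_V)=\mathbb E_{u,u'}\Big[\chi_{(\alpha,\beta)}(u)\,\chi_{(\alpha',\beta')}(u')\,\chi_{\beta+\beta'}(x_{W^0})\,F(u,z)\overline{F(u',z)}\Big].$$
For fixed $u,u'$, the function of $x_V$ in brackets belongs to $\mathcal C_{j-1}$. For $j\ge2$ this follows from Lemma 3, since characters are 1-phases. For $j=1$, Lemma 3 says that $F(u,z)\overline{F(u',z)}$ is a constant of modulus one, and $|\beta+\beta'|\le2k_1$.

Let $S=\operatorname{supp}\alpha\cup\operatorname{supp}\alpha'$. This set has at most $2k$ elements and is disjoint from $V$. Condition on the entries of $\omega$ at the coordinates in $S$. This fixes $c_\alpha c_{\alpha'}$.

Under this conditioning, the restrictions of $g_1,\dots,g_{j-1},h$ to $V$ are still mutually independent, and each is $K_{j-1}$-wise independent. Take as fixed partition the common refinement of $\rho$ and $\pi(g)$, restricted to $V$. This gives a $(j-1)$-system on $V$ whose output is $X_V$. The functions $T_{\alpha\beta}$ depend on $g$ but not on $\omega$, so the induction hypothesis applies to their products.

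Hence our term of (3) is within $e_{j-1}$ of $\mathbb E[c_\alpha c_{\alpha'}]\,\langle T_{\alpha\beta},T_{\alpha'\beta'}\rangle$, where the inner product is under the uniform distribution. Summing over all terms,
$$|\mathbb ER_\ell(X)|^2\le\sum_{(\alpha,\beta),(\alpha',\beta')\in\mathcal A}\mathbb E[c_\alpha c_{\alpha'}]\,\langle T_{\alpha\beta},T_{\alpha'\beta'}\rangle+N^{2k}e_{j-1}.\tag{4}$$

**Step 4: orthogonality.** Let $y'$ be an independent copy of $y$. Then
$$\mathbb E[c_\alpha c_{\alpha'}]=\mathbb E\prod_{i\in S}\chi_{\alpha_i}\big(h_i(y_{C(i)})\big)\,\chi_{\alpha'_i}\big(h_i(y'_{C(i)})\big).$$
The maps $h_i$, $i\in S$, are independent. Average over them first and use (1). The result is zero if $\alpha\ne\alpha'$.

If $\alpha=\alpha'$, the result is the probability that $y_C=y'_C$ for every cell $C$ meeting $\operatorname{supp}\alpha$. The cells refine $\pi(g)$. So this probability is at most $q^{-b(\alpha)}$, where $b(\alpha)$ is the number of blocks of $\pi(g)$ meeting $\operatorname{supp}\alpha$.

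Also $\langle T_{\alpha\beta},T_{\alpha\beta'}\rangle=\mathbf 1[\beta=\beta']\,\|G_{\alpha\beta}\|_2^2$. Thus (4) gives
$$|\mathbb ER_\ell(X)|^2\le\sum_{(\alpha,\beta)\in\mathcal A}q^{-b(\alpha)}\|G_{\alpha\beta}\|_2^2+N^{2k}e_{j-1}.\tag{5}$$

**Step 5: averaging over $g$.** By Parseval, $\|G_{\alpha\beta}\|_2^2$ is the sum of $|\hat F(\gamma)|^2$ over the $\gamma$ extending $(\alpha,\beta)$. For each such $\gamma$ we have $b(\alpha)=\sigma_{g,k}(\operatorname{supp}\gamma)$. Each $\gamma$ with $|\gamma|\ge k$ arises from exactly one triple $(\ell,\alpha,\beta)$. Summing (5) over $\ell$ and using Cauchy–Schwarz gives
$$\big|\mathbb E[F(X)\mid g_j=g]-\mathbb EF\big|^2\le n\sum_{|\gamma|\ge k}|\hat F(\gamma)|^2\,q^{-\sigma_{g,k}(\operatorname{supp}\gamma)}+n^2N^{2k}e_{j-1}.$$
Now average over $g$. By Lemma 5 and $\sum_\gamma|\hat F(\gamma)|^2=1$, the right side has mean at most $e_j^2$. Jensen's inequality completes the proof. ∎

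## 4. Reductions

A map $\Phi:\Gamma^{n'}\to\Sigma^n$ is *local* if each output coordinate depends on at most one input coordinate. Composing with a local map preserves the class of $d$-phases and the class of $d$-thresholds.

A **reduction** $(n,m)\to(n',q)$ with error $\delta$ is a random local map $\Phi:\Gamma^{n'}\to\Sigma^n$ such that
$$\big|\mathbb E_\Phi\,\mathbb E(F\circ\Phi)-\mathbb EF\big|\le\delta$$
for every $d$-phase and every $d$-threshold $F$. Its *cost* is the number of random bits used to sample $\Phi$.

Independent reductions compose, and their errors and costs add. To see this, condition on the first map $\Phi$ and apply the second reduction to $F\circ\Phi$.

**Proposition 7.** For integers $d,D\ge1$ there is $A=(2D)^{O(d)}$ with the following property. Suppose $N=nm$ satisfies $q\le N\le q^D$, and let $0<\delta\le1/2$.

**(a)** There is a reduction $(n,m)\to(n,q)$ with error $\delta$ and cost at most $A\log(N/\delta)$.

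**(b)** If also $q^{15d}\le n$ and $q\ge A\log(1/\delta)$, there is a reduction $(n,m)\to(\lfloor3dn/q\rfloor,q)$ with the same error and cost bounds.

Both can be sampled and evaluated in time polynomial in $n$ and the cost.

*Proof.* Put $\eta=\delta/(C_0N^{2d})$. By Lemma 4, it suffices to achieve error $\eta$ for $d$-phases. Set
$$k_d=8\big(D+\lceil\log_q(1/\eta)\rceil\big),\qquad k_j=(20D)^{d-j}k_d.$$
Use $\theta=1$ in (a) and $\theta=q^{-2}$ in (b). Since $\log_q(1/\eta)\le\log(C_0/\delta)+2dD$, we can choose $A$ so that $2k_1\le A\log(1/\delta)$. Thus $q\ge2k_1$ in case (b), and Lemma 6 applies in both cases.

Take a $d$-system on $[n]$ in which $\rho$ has a single part. Let $\Phi$ be the map $y\mapsto X$. It is local, and it is determined by $g_1,\dots,g_d,h$.

*Error.* We show by induction that $e_j\le q^{-k_j/8}$ for $1\le j\le d$. First,
$$N^{2k_j}e_{j-1}\le q^{-k_j/2}.$$
For $j=1$ the left side is zero. For $j\ge2$ it is at most $q^{2Dk_j-20Dk_j/8}=q^{-Dk_j/2}$. Now use (2), together with $3n^2\le N^2\le q^{2D}$ and $k_j\ge8D$:
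$$e_j^2\le3n^2q^{-k_j/2}\le q^{2D-k_j/2}\le q^{-k_j/4}.$$
This completes the induction. In particular $e_d\le q^{-D}\eta\le\eta/2$.

*Cost.* We sample $d+1$ sequences that are $K_d$-wise independent, where $K_d\le5k_1$. Their entries have $O(\log N)$ bits. The cost is therefore $O(dk_1\log N)$. Since $\log N\le D\log q$, this is at most $(2D)^{O(d)}\log(N/\delta)$.

*Number of inputs.* There are at most $n$ cells. Adding unused inputs proves (a).

For (b), let $Z_j$ count the coordinates at which $g_j$ is private, and write $k=k_1$. Then
$$\mathbb E\big[Z_j(Z_j-1)\cdots(Z_j-k+1)\big]\le(n/q^2)^k,$$
so $\Pr[Z_j\ge n/q+k]\le q^{-k}$. Coordinates that are private under no $g_j$ form at most $t^d$ cells. Hence, except with probability $dq^{-k}$, the number of cells is at most
$$q^{14d}+d(n/q+k)\le3dn/q.$$
Here we used $q^{15d}\le n$ and $k\le q\le n/q$.

If there are more than $3dn/q$ cells, replace $\Phi$ by a constant map. This adds at most $2dq^{-k}$ to the error. That is at most $\eta/2$, because $k\ge dk_d\ge8d+\log_q(1/\eta)$. ∎

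## 5. Proof of Theorem 1

Let $A=(2d)^{O(d)}$ be given by Proposition 7 with $D=60d$. For the original parameters, put $u=\log(nm)$ and $v=\log(1/\varepsilon)\ge2$. With $C_1$ a sufficiently large absolute constant, set
$$R=\lceil C_1d\log(2+u)\rceil,\qquad\delta=\frac{\varepsilon}{2R},\qquad\lambda=A\log(1/\delta)+9d^2.$$
Let $Q$ be the least power of two that is at least $\lambda^{30d}$.

We compose reductions in three stages. In their description, $(n,m)$ denotes the current dimension and alphabet size.

**Stage 1: shrink the alphabet.** While $m>\max(n,Q)$, apply Proposition 7(a) with error $\delta$ and $q=2^{\lceil(\log m)/2\rceil}$. This is allowed because $q\le nm\le m^2\le q^4$. Each round multiplies $\log m$ by at most $2/3$.

**Stage 2: shrink the dimension.** Repeat the following while $n>Q$. At the start of the first round we have $m\le n$, and we will maintain this.

Let $q$ be the largest power of two with $q^{15d}\le n$. Then $(2q)^{15d}>n>\lambda^{30d}$, so $q\ge\lambda$. Also $n<q^{30d}$, so $q\le nm\le q^{60d}$. Apply Proposition 7(b) with error $\delta$. Since $3d\le\sqrt q$, the new parameters satisfy
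$$m'=q\le n'=\lfloor3dn/q\rfloor\le n/\sqrt q\le n^{1-1/(60d)}.$$

Stages 1 and 2 take at most $R$ rounds in all, so their total error is at most $\varepsilon/2$. In Stage 1 we have $\log N\le2\log m$, and in Stage 2 we have $\log N\le2\log n$. These bounds decrease geometrically and sum to $O(du)$. The two stages therefore cost
$$O(A)\big(du+R\log(1/\delta)\big).$$

**Stage 3: pair the coordinates.** Now $n,m\le Q$. Add unused coordinates so that $n$ is a power of two, still at most $Q$. Add unused bits to each symbol so that $m=Q$.

While $n>1$, do the following. Regard pairs of symbols as single symbols. This is a reduction $(n,Q)\to(n/2,Q^2)$ with no error and no cost. Then apply Proposition 7(a), with $q=Q$ and error $\varepsilon/(2\log Q)$, to reach $(n/2,Q)$. This is allowed because $Q\le N\le Q^3$.

After at most $\log Q$ rounds a single symbol remains, and we choose it uniformly. Stage 3 has error at most $\varepsilon/2$ and cost $O(A)\log Q\,(\log Q+v)$.

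**Seed length.** The generator applies the composed local map to the final symbol. It is explicit, and its error is at most $\varepsilon$. Both $R$ and $\log Q$ are at most $(2d)^{O(1)}\log(u+v)$. So the seed length is at most
$$(2d)^{O(d)}\big(u+v\log(u+v)+\log^2(u+v)\big).$$
Finally, $\log^2(u+v)=O(u+v)$, and
$$v\log(u+v)=v\log v+v\log(1+u/v)\le v\log v+2u.$$
This proves the first bound.

For the second bound, run only Stage 3. Take $D=3$, let $Q$ be the least power of two that is at least $\max(n,m)$, and use error $\varepsilon/\log(2n)$ in each round. There are $\lceil\log n\rceil$ rounds, each of cost $2^{O(d)}\log(nm/\varepsilon)$. ∎

## 6. Proof of Corollary 2

**1.** Apply Theorem 1 with $m=2$ and error $\varepsilon/\sqrt M$. For each $a\in\mathbb Z_{M'}$, the function $e^{2\pi\mathrm iaP/M'}$ is a $d$-phase. Let $\Delta_a$ be the error of the generator on it. By Cauchy–Schwarz and Parseval, the total variation distance is at most
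$$\tfrac12\Big(\sum_a|\Delta_a|^2\Big)^{1/2}\le\varepsilon.$$

**2.** The Boolean case is Theorem 1 with $m=2$. In general, write the product distribution as $(\phi_1(U_1),\dots,\phi_n(U_n))$. Here the $\phi_i$ are the nondecreasing quantile functions, and the $U_i$ are independent and uniform on $(0,1)$.

Let $m$ be the least power of two that is at least $4n(d+1)/\varepsilon$. For each $a\in[m]$, choose any point $w_a\in((a-1)/m,a/m)$. The uniform measure on these points and Lebesgue measure differ by at most $2/m$ on every interval.

Let $P$ be a real polynomial of degree at most $d$, and fix all coordinates but the $i$-th. The set of values of $U_i$ for which $P\ge0$ is a union of at most $d+1$ intervals, because $\phi_i$ is monotone. Replace the $U_i$ one at a time by uniformly chosen points $w_a$. This changes $\Pr[P\ge0]$ by at most $2n(d+1)/m\le\varepsilon/2$.

The function $x\mapsto\mathbf 1[P(\phi_1(w_{x_1}),\dots,\phi_n(w_{x_n}))\ge0]$ is a $d$-threshold on $[m]^n$. Apply Theorem 1 with error $\varepsilon/2$, and output the point $(\phi_i(w_{x_i}))_{i\le n}$. The seed length is as claimed, since $\log m=O_d(\log(n/\varepsilon))$.

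**3.** Every point of the unit disc is the mean of a random point of the unit circle. Replace each value of each $f_S$ independently by such a random point. This writes $\prod_Sf_S$ as an average of $d$-phases.

**4.** A Boolean function of thresholds $f_1,\dots,f_r$ is a sum of at most $2^r$ products, in each of which the $i$-th factor is $f_i$ or $1-f_i$. By Lemma 4, it is a combination of $d$-phases whose coefficients have total absolute value at most $(2+2C_0(2n)^{2d})^r=n^{O(dr)}$. Apply Theorem 1 with error $\varepsilon n^{-O(dr)}$. ∎
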